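# Antimonotonicity for Real Polynomial Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** A proof of the Antimonotonicity Conjecture of Dawson, Grebogi, Yorke, Kan and Koçak for an open and dense set of one-parameter families of real cubic maps. The proof works in every degree when the attractor contains all of the critical points. It rests on the construction of critically finite maps with prescribed combinatorics. We also show that topological entropy is nowhere monotone along a generic cubic family, within the locus of maps which are mixing on an interval containing both critical points.

## 1. Introduction.

In the real quadratic family, a periodic orbit which has once appeared never disappears. This paper is about the opposite behavior, conjectured in 1992 to be unavoidable when two critical points share a chaotic attractor.

Section 2 states the conjecture and our two results, Theorems 2.4 and 2.5, and compares them with earlier work.

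Section 3 approximates every chaotic map by critically finite maps in which a single orbit runs through all of the critical points. The method is the one used by Bonifant, Milnor and Sutherland [BMS1]: write down a finite combinatorics on the real line, realize it by the Thurston algorithm, and identify the result by a uniqueness theorem.

Section 4 constructs a thick invariant Cantor set for these maps and their perturbations.

Section 5 shows that a family passing through such a map has parameters at which two critical orbits cross this Cantor set at the same moment, one creating periodic orbits and the other destroying them. This behavior survives $C^1$-small changes of the family, and Theorem 2.4 follows.

Section 6 treats topological entropy.

## 2. Antimonotonicity

Fix a degree $d\ge 3$ and a sign $\sigma=\pm1$, and set $b=d-1$. Let $\mathcal P\subset\mathbb R^{b}$ be the open set of polynomials
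$$f(x)=\sigma x^d+a_{d-2}x^{d-2}+\cdots+a_0$$
with $b$ distinct real critical points. These points cut $\mathbb R$ into $d$ ***laps***. All periodic orbits in this paper are real.

A ***family*** is a map $t\mapsto f_t$ from $[0,1]$ to $\mathcal P$. We let $\mathfrak F$ denote either the space of $C^r$ families, for a fixed $1\le r\le\infty$, or the space of families which are affine in $t$.

**Definition 2.1.** The ***order type*** of a periodic orbit $z_1<\cdots<z_N$ is the permutation of $\{1,\dots,N\}$ induced by the map. For $t_1<t_2$, an order type is ***created*** on $[t_1,t_2]$ if it occurs for $f_{t_2}$ but not for $f_{t_1}$. It is ***annihilated*** in the opposite case.

A parameter is ***antimonotone*** if each of its neighborhoods contains an interval on which infinitely many order types are created, and also an interval on which infinitely many are annihilated.

An orbit keeps its order type for as long as it can be continued, so these events are true bifurcations. The antimonotone parameters of a family form a closed set.

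**Definition 2.2.** A ***chaotic attractor*** is a union $A=A_0\cup\cdots\cup A_{m-1}$ of compact intervals with disjoint interiors, permuted cyclically by $f$, such that every nondegenerate subinterval of $A_0$ has an iterate equal to $A_0$. Every transitive cycle of intervals of a piecewise monotone map has this form (compare [R]).

The ***chaotic locus*** $\mathcal C$ consists of those $f\in\mathcal P$ with a chaotic attractor such that each critical point is interior to some $A_i$. Let $\mathcal C_1\subset\mathcal C$ be the part where $m=1$.

**Conjecture 2.3** (Antimonotonicity; see [DGYKK], [MT]). *A smooth family of interval maps has an antimonotone parameter if, for some member, two critical points with disjoint orbits lie in the interior of a chaotic attractor.*

Constant families show that some genericity must be understood. For cubic maps the hypothesis implies that the family meets $\mathcal C$.

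**Theorem 2.4.** *Let $d\ge3$.*

1. *There is an open and dense subset of $\mathfrak F$ in which every family that meets $\mathcal C$ has an antimonotone parameter.*
2. *For a residual set of families, every parameter $t$ with $f_t\in\mathcal C$ is antimonotone.*

Let $\mathbf h(f)$ be the topological entropy, that is, the exponential growth rate of the number of laps of $f^n$. It is continuous on $\mathcal P$. (See [MS], [MTh].)

**Theorem 2.5.** *Let $d=3$. For a residual set of families, the function $t\mapsto\mathbf h(f_t)$ fails to be monotone in every neighborhood of every parameter with $f_t\in\mathcal C_1$.*

**Remark 2.6 (Earlier Work).** Kan, Koçak and Yorke [KKY] proved antimonotonicity near nondegenerate homoclinic tangencies of dissipative plane diffeomorphisms. For interval maps, Dawson, Grebogi and Koçak [DGK] described the geometric mechanism: the direction of bifurcation reverses when one critical orbit passes across another critical point. This mechanism is Step 3 of Section 5. The covering argument in Step 2 is a form of Newhouse's gap lemma [N].

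Bruin and van Strien [BvS2] gave examples in which entropy is not monotone in a single critical value. In the other direction, the sets of constant entropy are connected ([MT], [BvS1]), and bifurcations are monotone along bones, where all but one of the critical orbits are tied down ([MT], [LSvS], [BMS1]). We know of no earlier proof of the conjecture for a dense set of cubic families.

**Remark 2.7 (What is Not Proved).** We do not treat arbitrary smooth maps, or polynomials of higher degree with critical points outside the attractor. Nor do we classify the exceptional families.

### Standard facts

Maps in $\mathcal P$ have negative Schwarzian derivative away from their critical points. We use the following results. (See [dMvS].)

- **(F1)** If a cycle is not repelling, then there is an open interval, containing a critical point and mapped into itself by an iterate, all of whose points converge to the cycle.
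- **(F2)** If all cycles are repelling, then every nondegenerate interval with bounded orbit has an iterate containing a critical point.
- **(F3)** If all cycles are repelling, then the map is uniformly expanding along bounded orbits which avoid a given neighborhood of the critical points.

By (F1), every cycle of a map in $\mathcal C$ is repelling.

Now fix $f_*\in\mathcal C$, and a cycle $O$ lying in the interiors of the $A_i$. Choose a compact interval in the interior of each $A_i$, so that the union $K$ of these intervals has $O$ and all critical points in its interior. For $f$ near $f_*$ we write $O$ also for the continuation of this cycle. A point is ***good*** if its orbit lands on $O$.

**Lemma 2.8.** *There is a neighborhood $\mathcal N$ of $f_*$ such that the following holds for $f\in\mathcal N$. Let $L$ be a nondegenerate interval containing a good point.*

**(a)** *Each component of $K$ is contained in some iterate of $L$.*

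**(b)** *For each $z\in\operatorname{int}K$ there is a point $x\in\operatorname{int}L$ with $f^n(x)=z$ for some $n$, such that none of $x,\dots,f^{n-1}(x)$ is critical.*

**(c)** *Given finitely many good points in $\operatorname{int}K$, and a neighborhood of each, some periodic orbit meets all of these neighborhoods.*

*Proof.* Let $p_*$ be a point of $O$ for $f_*$, of period $\ell$. Choose $\delta$ so that $[p_*-\delta,p_*+\delta]\subset A$, and so that $(f^{2\ell})'>1$ on this interval for all $f$ near $f_*$. Some iterate of $L$ contains the continuation of $p_*$. Hence a later iterate contains $[p_*+\delta/2,\,p_*+\delta]$ or $[p_*-\delta,\,p_*-\delta/2]$. Each $A_i$ is an $f_*$-iterate of each of these two fixed intervals. This gives (a) for $f$ near $f_*$.

For (b), use (a) to choose $n$ and a point $x\in\operatorname{int}L$ at which $f^n-z$ changes sign. If one of $x,\dots,f^{n-1}(x)$ were critical, then $f^n$ would have a local extremum at $x$.

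For (c), arrange small closed neighborhoods in a cycle. By (a), each has an iterate covering the next. ∎

## 3. Chain Combinatorics

**Definition 3.1.** A map $g\in\mathcal N$ is a ***chain map*** if its critical points can be numbered so that its mapping pattern is
$$c_1\mapsto\cdots\mapsto c_2\mapsto\cdots\mapsto c_b\mapsto\cdots\mapsto p\in O .$$

**Theorem 3.2.** *The map $f_*$ is a limit of chain maps.*

The proof uses two known results. A ***combinatorics*** is a self-map of a finite set $X\subset\mathbb R$ which takes adjacent points to distinct points. Its piecewise linear model is linear on each ***edge***, that is, on each interval between adjacent points. The combinatorics is ***expansive*** if each edge has an iterate containing a turning point of the model.

**Realization Theorem** (Thurston; see [P], [BMS2]). *Suppose that an expansive combinatorics has $b$ turning points and the same sequence of rising and falling laps as the maps in $\mathcal P$. Then there are a map $g\in\mathcal P$ and an increasing embedding $X\to\mathbb R$ which conjugates the combinatorics to $g$ and sends the turning points to the critical points.*

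**Rigidity Theorem** (Kozlovski, Shen and van Strien [KSvS], together with Shen [S]). *Let $f,g\in\mathcal P$ have bounded critical orbits and only repelling cycles. Number their critical points from left to right. If $f^n(c_i^f)-c_j^f$ and $g^n(c_i^g)-c_j^g$ have the same sign for all $n,i,j$, then $f=g$.*

Here the hypothesis and (F2) give a topological conjugacy on $\mathbb R$. The maps are then quasiconformally conjugate by [KSvS], and affinely conjugate because there is no invariant line field on the Julia set [S].

*Proof of Theorem 3.2.* Write $f=f_*$. For this proof only, number the critical points from left to right.

**Step 1. The combinatorics.** Given a small $\varepsilon>0$, Lemma 2.8(a), or Definition 2.2 directly, provides a good point of $A$ whose orbit $X$ is $\varepsilon$-dense in $A$. The restriction $f|X$ is one-to-one except for a single pair of points in the finite set $f^{-1}(O)$. One point of this pair lies in $O\subset\operatorname{int}A$, so the pair is not adjacent in $X$ when $\varepsilon$ is small. Thus $f|X$ is a combinatorics.

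Its model has exactly $b$ turning points $x_1,\dots,x_b$. Here $x_j$ is either $c_j$ itself or one of the two neighbors of $c_j$ in $X$. No $x_j$ lies in $O$, so these points occur one after another along the preperiodic part of the orbit.

Suppose that some edge has no iterate containing a turning point of the model. An interval with endpoints in $X$ which contains $c_j$ also contains $x_j$. Hence no $f$-iterate of the edge contains a critical point. Both endpoints of the edge land on $O$, so some iterate joins two distinct points of $O$. This iterate contains a nondegenerate subinterval of $A$, which eventually covers a critical point. This contradiction proves expansiveness.

The Realization Theorem now yields $g_\varepsilon\in\mathcal P$ and an embedding $h_\varepsilon:X\to\mathbb R$. All critical points of $g_\varepsilon$ are strictly preperiodic, so all of its cycles are repelling.

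**Step 2. Passing to a limit.** The maps $g_\varepsilon$ have bounded critical orbits, and so form a bounded set. Choose a sequence $\varepsilon\to0$ along which $g_\varepsilon\to g$, the critical points converge to points $c_j^g$, and the graphs of the $h_\varepsilon$ converge to a compact set $\Gamma\subset A\times\mathbb R$.

The polynomial $g$ has no attracting cycle, since such a cycle would persist. The set $\Gamma$ projects onto $A$, is forward invariant under $f\times g$, and contains each $(c_j,c_j^g)$. It is also monotone: if $(x,y)$ and $(x',y')$ belong to $\Gamma$ and $x<x'$, then $y\le y'$. We claim:

$(*)$ *If $[x,x']$ contains a nondegenerate interval $L\subset A$, then $y<y'$.*

Otherwise $L\times\{y\}\subset\Gamma$, and hence $f^n(L)\times\{g^n(y)\}\subset\Gamma$ for all $n$. Choose $n$ so that $f^n(L)=f^{n+m}(L)$ is the interval $A_i$ having $c_1$ in its interior. By monotonicity, $g^n(y)=c_1^g=g^{n+m}(y)$. Then $g$ has a superattracting cycle, which is impossible.

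In particular the points $c_j^g$ are distinct, so $g\in\mathcal P$.

**Step 3. All cycles of $g$ are repelling.** Otherwise (F1) gives an interval $J$ attracted to a cycle and containing both $c_j^g$ and $g^k(c_j^g)$, for some $j$ and some $k\ge1$. Since $f^k(c_j)\neq c_j$, there is a nondegenerate interval $L\subset A$ strictly between these two points. All fibers of $\Gamma$ over $L$ lie in $J$.

Now $L$ contains points landing on two different cycles in $\operatorname{int}A$. The non-repelling cycle of $g$ must therefore lie in the fibers over each of these two cycles. This contradicts $(*)$.

**Step 4. Identifying the limit.** Let $\Gamma_x$ be the convex hull of the fiber over $x$. By $(*)$, it can contain $c_j^g$ only if $x=c_j$. It follows that $g(\Gamma_x)\subset\Gamma_{f(x)}$. The orbit of $x$ meets the critical set only finitely often, so (F2) forces $\Gamma_x$ to be a single point.

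Thus $\Gamma$ is the graph of a function $H$ with $H\circ f=g\circ H$. By $(*)$, the numbers $x-c_j$ and $H(x)-c_j^g$ always have the same sign. The Rigidity Theorem gives $g=f$, and then (F2) gives $H(x)=x$.

Hence $g_\varepsilon\to f$ and $h_\varepsilon(O)\to O$. For small $\varepsilon$ the cycle $h_\varepsilon(O)$ is the continuation of $O$, so $g_\varepsilon$ is a chain map. ∎

Now let $g$ be a chain map, numbered as in Definition 3.1. Choose $n_j\ge1$ with $g^{n_j}(c_j)=c_{j+1}$ for $j<b$, and $g^{n_b}(c_b)=p$. For $f$ near $g$, all of these points have continuations, and we set
$$u_j(f)=f^{n_j}(c_j)-c_{j+1}\quad(j<b),\qquad u_b(f)=f^{n_b}(c_b)-p .$$

**Transversality Theorem** ([vS], [LSvS]). *The functions $u_1,\dots,u_b$ are local coordinates on $\mathcal P$ near $g$.*

## 4. Gaps

Fix a chain map $g$. We will choose open intervals $c_j\in U_j\subset W_j$, with $U_j$ much smaller than $W_j$, so that the orbit of $\partial U_j$ never returns to any $W_i$.

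By Lemma 2.8(b), there are good points $z^\pm_0$ just to the right and left of $p$ whose orbits avoid the critical points. Pulling them back along $O$ gives sequences $z_i^\pm\to p$. The union $Y$ of the orbits of all these points is compact and contains no critical point.

Make the following two choices for $j=1,\dots,b$ in turn.

- Choose $W_j\ni c_j$ with closure in $\operatorname{int}K$. This closure should avoid $Y$, the closures of the earlier $W_i$, the orbits of the earlier $\partial U_i$, and all points of the orbit of $c_1$ other than $c_j$.
- The iterate $g^{n_j+\cdots+n_b}$ has a local extremum at $c_j$ with value $p$. So there are arbitrarily small intervals $U_j\ni c_j$ whose two endpoints have the same image under $g$, and are sent by this iterate to one of the $z_i^\pm$. Take $U_j$ so small that each component of $W_j\smallsetminus U_j$ has length greater than $400|U_j|$.

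For small $U_j$, the orbit of $\partial U_j$ follows that of $c_j$ without meeting a critical point, and then enters $Y$. After time zero it therefore avoids the closures of $W_1,\dots,W_j$. It avoids the later ones by their construction. Writing $U=\bigcup U_j$ and $W=\bigcup W_j$, we have
$$f^n(\partial U)\cap\overline W=\emptyset\qquad\text{for all }n\ge1\tag{4.1}$$
when $f=g$. The same holds for $f$ near $g$, if we keep $W$ fixed and continue $\partial U$ as a set of good points.

Let $I$ be the convex hull of the orbits of $\partial U$ and $z_0^\pm$. Then $p\in\operatorname{int}I$. Each component of $I\smallsetminus U$ maps monotonically into $I$. Let $\Lambda$ be the set of points of $I$ whose orbits never enter $U$.

By (F3), the map $g$ is uniformly expanding on $\Lambda$, and this persists for $f$ near $g$. So $\Lambda$ is nowhere dense, and each of its points has a continuation with the same itinerary. Along a $C^1$ family, the velocity of this continuation is
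$$\dot x=-\sum_{i\ge0}\frac{\dot f(f^i(x))}{(f^{i+1})'(x)} .\tag{4.2}$$
The series converges uniformly, so $\dot x$ depends continuously on $x$, $f$ and $\dot f$.

**Definition 4.1.** A ***gap*** is a component of the set of points whose orbits enter $U$. By (4.1), the first entry time $n$ is constant on a gap $J$, and $f^n$ maps $J$ diffeomorphically onto some $U_j$. We call $n$ the ***order*** of $J$. The endpoints of a gap are good.

**Lemma 4.2.** *For $f$ near $g$, the distance from a gap $J$ to $p$ is at least $100|J|$. So is the distance from $J$ to any other gap of the same or smaller order.*

*Proof.* Let $J^*$ be the component of $f^{-n}(W_j)$ which contains $J$. Suppose that $f^i(J^*)$ contains a critical point for some $i<n$. Since it also contains $f^i(J)$, it contains a point of $\partial U$. This point maps into $W_j$, contrary to (4.1). Thus $f^n:J^*\to W_j$ is a diffeomorphism.

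Let $J_-$ and $J_+$ be the components of $J^*\smallsetminus J$. Negative Schwarzian derivative implies that $f^n$ decreases the cross-ratio $|J_-||J_+|/(|J||J^*|)$. Therefore
$$\frac{|J_\pm|}{|J|}\ \ge\ \frac{|J_-||J_+|}{|J||J^*|}\ \ge\ \frac{400^2}{801}\ >\ 100 .$$

The interval $J^*$ does not contain $p$, since $O$ avoids $W$. If it met another gap $J'$, then it would contain an endpoint of $J'$. For $J'$ of smaller order this contradicts (4.1). For $J'$ of order $n$ it contradicts the injectivity of $f^n$ on $J^*$. ∎

In particular no two gaps share an endpoint, so $\Lambda$ has no isolated points near $p$.

## 5. Creation and Annihilation

In this section we prove the following, and deduce Theorem 2.4.

**Theorem 5.1.** *Consider a $C^1$ family which passes through a chain map $g$ at $t=0$, and along which $u_{b-1}$ and $u_b$ have nonzero derivatives at $t=0$. Then for every small $\varepsilon>0$, each sufficiently $C^1$-close family has an antimonotone parameter in $[-2\varepsilon,2\varepsilon]$.*

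*Proof.* Write $c=c_{b-1}$ and $\hat c=c_b$. Put $u=u_{b-1}$, $\ \hat k=n_b$ and $k=n_{b-1}+n_b$. We follow the two points
$$\hat y(t)=f_t^{\hat k}(\hat c),\qquad y(t)=f_t^{k}(c)=f_t^{\hat k}(\hat c+u).$$

**Step 1. Speeds.** Let $S\ne0$ be the derivative of $u_b=\hat y-p$ at $t=0$ for the given family. Since $\hat c$ is critical, $y-p$ has the same derivative there. Put $\kappa=2|S|/3$.

Take $\varepsilon$ small, and then take any family close enough to the given one. By (4.2), the following hold for $|t|\le3\varepsilon$.

- For all $x\in\Lambda$ in a fixed neighborhood of $p$, the derivatives of $y-x$ and $\hat y-x$ have the sign of $S$ and modulus between $\kappa$ and $2\kappa$.
- Both $|y-p|$ and $|\hat y-p|$ are at most $7\kappa\varepsilon$.
- The function $u$ has one sign on $[\varepsilon/2,3\varepsilon]$ and the other sign on $[-3\varepsilon,-\varepsilon/2]$.

**Step 2. Simultaneous crossings.** We claim that each of the intervals $[\varepsilon,2\varepsilon]$ and $[-2\varepsilon,-\varepsilon]$ contains a parameter at which both $y$ and $\hat y$ belong to $\Lambda$.

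For a gap $J$, let $T_J$ be the interval of parameters in $[-3\varepsilon,3\varepsilon]$ for which $y\in J$. By Lemma 4.2, any gap met by $y$ lies close to $p$, so the speed bounds apply to its endpoints. They give $|T_J|\le|J(t)|/\kappa$ for every $t\in\overline{T_J}$. Combining this with Lemma 4.2, we obtain
$$|T_J|\le\frac{7\varepsilon}{100},\qquad \operatorname{dist}(T_J,T_{J'})\ \ge\ 50\min\big(|T_J|,|T_{J'}|\big)\quad\text{for }J\neq J'.\tag{5.1}$$
For the second inequality, let $J$ be the gap of larger order. When $y$ is at an endpoint of $J$, its distance from $J'$ is at least $100|J|$. This distance changes at speed at most $2\kappa$.

The intervals $\hat T_J$, defined using $\hat y$, satisfy the same bounds.

If the claim fails, then intervals of these two kinds cover an interval of length $\varepsilon$. Take a minimal finite subcover $G_1,\dots,G_s$, ordered from left to right. Consecutive members overlap, so the two kinds alternate. By (5.1),
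$$\min\big(|G_{i-1}|,|G_{i+1}|\big)\ \le\ |G_i|/50\qquad\text{for }1<i<s.$$
Starting from the two neighbors of a longest member and moving outward, the lengths therefore fall by a factor of at least $50$ at each step. The total length is less than $4\cdot7\varepsilon/100<\varepsilon$. This contradiction proves the claim.

**Step 3. Directions.** Say that $c$ ***advances*** if $S\cdot(f^k)''(c)<0$, and that it ***retreats*** if this product is positive. Make the same definition for $\hat c$, using $\hat k$.

The image under $f^k$ of a small neighborhood of $c$ lies on one side of $y$, which we call the ***inner side***. Thus $c$ advances exactly when the points of $\Lambda$ pass to the inner side as $t$ increases.

The direction of $\hat c$ is constant for $|t|\le3\varepsilon$. On the other hand,
$$(f^k)''(c)=(f^{\hat k})'(\hat c+u)\cdot(f^{n_{b-1}})''(c)$$
changes sign with $u$. So on one of the two intervals of Step 2, one of our critical points advances while the other retreats. Let $t_*$ be the parameter which Step 2 provides in that interval. The next lemma, applied to both critical points, shows that $t_*$ is antimonotone. ∎

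**Lemma 5.2.** *If $c$ or $\hat c$ advances at $t_*$, then every neighborhood of $t_*$ contains an interval on which infinitely many order types are created. If it retreats, the same holds with annihilation in place of creation.*

*Proof.* Reversing $t$ interchanges the two statements. We treat the case where $c$ advances. The case of $\hat c$ is the same, with the point $w$ below omitted.

First we record what an order type says about laps. Let $z_1<\cdots<z_N$ be a periodic orbit. Call $z_i$ ***turning*** if $1<i<N$ and $f(z_i)$ is a local extremum of the sequence $f(z_1),\dots,f(z_N)$. Suppose that there are exactly $b$ turning points. Then for every map in $\mathcal P$ with an orbit of this type, the $j$-th critical point from the left lies between the two neighbors of the $j$-th turning point. Hence the order type determines the lap of each non-turning point. It also places each turning point in one of the two laps adjacent to the corresponding critical point.

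At $t_*$, the interval between $y$ and $\hat y$ contains an endpoint of a gap. By Lemma 2.8(b), we can therefore find a good point $w$, with non-critical orbit, strictly between $\hat c$ and $\hat c+u$. It persists for $t$ near $t_*$.

Endpoints of gaps accumulate at $y(t_*)$. Choose three of them, $x_1$, $q$ and $x_2$, which $y$ meets in this order at times as close to $t_*$ as we please. Let $t_1$ and $t_2$ be the times at which it meets $x_1$ and $x_2$. There is a gap between $x_1$ and $q$, so their itineraries differ. Let $\nu\ge0$ be the first time at which their orbits lie in different laps.

At time $t_2$, the point $q$ lies on the inner side of $y$ and close to it. So $q=f^k(x)$ for some point $x$ close to $c$, with $f^k$ monotone between $c$ and $x$. The point $x$ is good.

Apply Lemma 2.8(c) to $f_{t_2}$, with the following good points:

- the points $x$ and $w$;
- for each $j$, one point in $U_j$, and one in each component of $W_j\smallsetminus\overline{U_j}$. These exist by Lemma 2.8(b).

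We obtain a periodic orbit $P$ passing as close as we wish to all of them. Let $\tilde x\in P$ be the point near $x$.

The orbit $P$ has exactly $b$ turning points, one in each $U_j$. The points $f^i(x)$ with $1\le i\le k+\nu$ lie outside $U$, with the single exception of $f^{n_{b-1}}(x)$. That point is on the same side of $\hat c$ as $w$, and farther away. So if the approximation is close enough, then for $1\le i\le k+\nu$ the point $f^i(\tilde x)$ is not turning, and lies in the same lap as $f^i(x)$.

Suppose that $f_{t_1}$ has an orbit of the same type, and let $\xi$ correspond to $\tilde x$. We now work with $f=f_{t_1}$. The point $\xi$ lies in a lap adjacent to $c$, and $f^i(\xi)$ lies in the same lap as $f^i(c)$ for $1\le i<k$. It follows that $f^k(\xi)$ lies weakly on the inner side of $y(t_1)=x_1$.

However, the orbit of $f^k(\xi)$ follows the laps of the orbit of $q$ up to time $\nu$. So $f^k(\xi)$ lies strictly on the same side of $x_1$ as $q$ does. This is the outer side, because $y$ has not yet met $q$. The contradiction shows that the type of $P$ is created on $[t_1,t_2]$.

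Finally, let $\tilde x$ tend to the non-periodic point $x$. The periods of the orbits $P$ then tend to infinity, giving infinitely many types. ∎

*Proof of Theorem 2.4.* Let $T$ be a relatively open subinterval of $[0,1]$. Consider the families which either avoid $\mathcal C$ over $T$ or have an antimonotone parameter in $T$. Let $\mathfrak O_T\subset\mathfrak F$ be the interior of this set. We claim that $\mathfrak O_T$ is dense.

Any family outside $\mathfrak O_T$ can be approximated by one with $f_{t_0}=f_*\in\mathcal C$ for some $t_0\in T$. After adding a small constant, we may assume that $0<t_0<1$. By Theorem 3.2 there is a chain map $g$ arbitrarily close to $f_*$. By the Transversality Theorem, there are arbitrarily small vectors $e\in\mathbb R^b$ such that
$$t\ \mapsto\ f_t+(g-f_*)+(t-t_0)e$$
satisfies the hypothesis of Theorem 5.1 at $t_0$. This family belongs to $\mathfrak O_T$, which proves the claim.

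Taking $T=[0,1]$ gives assertion (1). For assertion (2), intersect the sets $\mathfrak O_T$ over a countable basis of intervals, and recall that the antimonotone parameters form a closed set. ∎

## 6. Topological Entropy

Now let $d=3$ and $f_*\in\mathcal C_1$, so that $K$ is a single interval. We will move along a bone until the second critical point becomes periodic. Only the first critical point can then affect the entropy.

**Proposition 6.1.** *Let $g$ be a chain map, and let $e$ be a vector with $du_2(e)\neq0$ at $g$. Arbitrarily close to $g$ there are maps $g^+$ and $g^-$ such that*
$$\mathbf h(g^+ +te)>\mathbf h(g^+)\qquad\text{and}\qquad \mathbf h(g^- -te)>\mathbf h(g^-)$$
*for all small $t>0$.*

*Proof.* By Lemma 2.8(b), there are sequences $\zeta_i^\pm$ converging to $p$ along $O$ from either side, whose orbits reach $c_2$ without meeting a critical point earlier. In Section 4, enlarge $Y$ to include these orbits up to, but not including, $c_2$. We keep the notation $y,\hat y,k$ of Section 5, with $c=c_1$ and $\hat c=c_2$.

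**Step 1. The two maps.** In the coordinates $(u_1,u_2)$ we have
$$\hat y-p=u_2,\qquad y-p=u_2+(a+o(1))\,u_1^2\quad\text{with }a\ne0 .$$
So the locus $y=p$ is a smooth curve $u_2=-(a+o(1))u_1^2$. On each half of this curve, $\hat y-p$ sweeps out a one-sided neighborhood of zero. By the intermediate value theorem, each half contains maps arbitrarily close to $g$ for which $\hat y$ is the continuation of some $\zeta_i^\pm$.

For such a map $f$, the point $c_1$ is good and its later orbit is non-critical. The point $c_2$ is periodic, and its cycle meets $U$ only at $c_2$.

The derivative of $y-p$ in the direction $e$ has the same sign on both halves, while $(f^k)''(c_1)$ has opposite signs. Choose $g^+$ on the half where $c_1$ advances in the direction $e$, and $g^-$ on the other half. It remains to show that the entropy of $f=g^\pm$ strictly increases in the advancing direction.

**Step 2. A Markov graph.** The points of the critical cycle lie in gaps of different orders. Mark the two critical orbits, the orbit of $\partial U$, and the endpoints of these gaps. This is a finite forward invariant set, and each of its edges has at least one good endpoint.

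Let $E\subset\overline{U_1}$ be an edge ending at $c_1$. Let $\mathcal G$ be the transition graph of the edges covered by iterates of $E$. By Lemma 2.8(a), each edge has an iterate containing $K\supset E$. Hence $\mathcal G$ is irreducible, and its edges fill the invariant interval $\bigcup_n f^n(K)$.

This interval contains both critical points. Each complementary half-line maps monotonically onto a half-line which starts in the interval, so the complement contributes no entropy. Therefore $\mathbf h(f)=\log\lambda$, where $\lambda$ is the spectral radius of $\mathcal G$.

**Step 3. An extra loop.** Replace the points of the critical cycle by small closed intervals, each mapped into the interior of the next, and shorten the adjacent edges accordingly. Now perturb $f$ slightly in the advancing direction. Continue $c_1$ as a critical point, and the other good marked points as preimages of $O$.

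Every covering relation of $\mathcal G$ persists. In addition, the new critical value $v$ of $c_1$ lies strictly beyond the continuation $v_0$ of the old one. So the image of $E$ also covers the interval between $v_0$ and $v$. Since $v_0$ is good, some iterate of this interval covers $E$.

We have thus gained a loop at $E$ whose first step differs from that of every loop of $\mathcal G$. Distinct concatenations of loops give distinct itineraries with respect to a finite partition into intervals of monotonicity. By [MS], their growth rate is a lower bound for the entropy.

The generating function of the first return loops of $\mathcal G$ at $E$ takes the value $1$ at $1/\lambda$. With the extra loop its value there exceeds $1$, so the growth rate exceeds $\lambda$. ∎

*Proof of Theorem 2.5.* For a relatively open interval $T\subset[0,1]$, consider the families which either avoid $\mathcal C_1$ over $T$, or satisfy $\mathbf h(f_t)<\mathbf h(f_{t'})$ for some $t<t'$ in $T$. Let $\mathfrak O_T^+$ be the interior of this set. Define $\mathfrak O_T^-$ in the same way, with the entropy inequality reversed. Since entropy is continuous, both inequalities are open conditions.

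To prove that these sets are dense, proceed as for Theorem 2.4. We reach a family passing through a chain map $g$ with a velocity $e$ such that $du_2(e)\ne0$. Translate this family so that it passes through $g^+$ or $g^-$. Step 3 above uses only the velocity of the family at that point, so the translate belongs to $\mathfrak O_T^+$ or $\mathfrak O_T^-$ respectively.

The required residual set is the intersection of all the sets $\mathfrak O_T^\pm$, as $T$ ranges over a countable basis. ∎
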